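\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[colorlinks=true,urlcolor=blue,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bd}{{\boldsymbol d}}
\newcommand{\kf}{\mathcal F}
\newcommand{\kg}{\mathcal G}
\newcommand{\kh}{\mathcal H}
\newcommand{\kr}{\mathcal R}
\newcommand{\ks}{\mathcal S}
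\newcommand{\kv}{\mathcal V}
\newcommand{\eps}{\varepsilon}

\title[Nash equilibria beyond the boundary format]{An envelope approach to Nash equilibria\\ beyond the boundary format}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use upper envelopes to study the maximal number of Nash equilibria of a generic $n$-player game in which one player has a large number $N$ of strategies. If the other players are binary, we prove that this maximum is $N^{n-1+o(1)}$. For an arbitrary format, we construct games with $\Omega(N^\kappa)$ equilibria, where $\kappa$ is explicit. We prove that $\kappa$ is the largest $s$ for which a positive fraction of all sets of $s$ strategies can be played together in equilibrium. For the formats $(2,d,N)$ with $d\ge3$, we improve the general upper bound for envelopes by a power of $N$. The underlying geometric theorem also shows that the Delaunay triangulation of $N$ points moving in the plane along polynomial trajectories of bounded degree undergoes $O(N^{3-\delta})$ flips for some $\delta>0$. This breaks the near-cubic bound known since 1991.
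\end{abstract}

\maketitle

\section{Introduction}

A finite game with generic payoffs has finitely many Nash equilibria \cite{Wil71}, and a basic question is how many it can have. For totally mixed equilibria, the answer is due to McKelvey and McLennan \cite{MM97}. Abo, Portakal, and Sodomaco \cite{APS25} interpret their number as the degree of the top Chern class of a vector bundle, and they separate the formats into two kinds. Within the boundary format this degree is positive, and the exceptional games form the Nash discriminant variety, whose components are described in \cite{NPST26}. Beyond the boundary format, where one player has many more strategies than the others, a generic game has no totally mixed equilibrium. All its equilibria come from smaller games, and their number is governed by best-response inequalities, which the vector bundle does not record.

For two players these inequalities are linear. The Upper Bound Theorem for polytopes and constructions with cyclic polytopes \cite{Kei97,vS99} show that the maximal number of equilibria of a generic $d\times N$ game has order $N^{\lfloor d/2\rfloor}$ for fixed $d$; see \cite{ITS26} for recent exact values. With more players the inequalities are multilinear. Progress has concentrated on games in which all players are binary \cite{HV24,KKV26}, and the general upper bound, due to Vidunas \cite{Vid17}, ignores the inequalities. Our aim is to find out what replaces the Upper Bound Theorem beyond the boundary format.

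We fix $\bd=(d_1,\ldots,d_{n-1})$ with $2\le d_1\le\cdots\le d_{n-1}$, and we let the number $N$ of strategies of player $n$ grow. We write $\mu(\bd,N)$ for the maximal number of equilibria of a generic game of format $(\bd,N)$, and we set
\[
D\coloneqq\sum_{i=1}^{n-1}(d_i-1),\qquad \kappa\coloneqq D-\left\lfloor\frac{d_{n-1}-1}{2}\right\rfloor .
\]
Vidunas' bound has order $N^{D+1}$. In Section~\ref{subsec: envelopes}, we relate equilibria to the vertices of the upper envelope of the payoff functions of player $n$. Together with a theorem of Sharir \cite{Sha94}, this gives our first result.

\begin{theorem*}[Theorem~\ref{thm: growth}]
We have $\mu(\bd,N)=\Omega(N^\kappa)$ and $\mu(\bd,N)=O(N^{D+\eps})$ for every $\eps>0$. In particular, for every number $n\ge2$ of players,
\[
\mu(2,\ldots,2,N)=N^{n-1+o(1)}.
\]
\end{theorem*}

The exponent $\kappa$ equals $\lfloor d_1/2\rfloor$ for two players, which is also the largest possible neighborliness of a $d_1$-polytope with many vertices. We prove that $\kappa$ keeps this second meaning in every format. Let $\sigma_s(\bd,N)$ be the maximal number, in a generic game, of sets of $s$ strategies of player $n$ that are contained in the support of some equilibrium.

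\begin{theorem*}[Theorem~\ref{thm: supports}]
For every $\bd$ there exists $\delta>0$ such that $\sigma_s(\bd,N)=\Theta(N^s)$ if $s\le\kappa$, and $\sigma_s(\bd,N)=O(N^{s-\delta})$ if $s>\kappa$.
\end{theorem*}

When $\kappa<D$, one would like to lower the exponent $D$ in the first theorem. The first such formats are $(2,d,N)$ with $d\ge3$. If the mixed strategy of the binary player is read as time, then the payoff functions of the last player become hyperplanes in motion. This brings us to an old problem of computational geometry: {\em how often can a convex hull, or a Delaunay triangulation, of algebraically moving points change?}

\begin{theorem*}[Theorem~\ref{thm: moving}, Corollaries~\ref{cor: 2dN} and~\ref{cor: Delaunay}]
Let $a\ge2$ and $e\ge1$. There exists $\delta>0$ such that the upper envelope of $N$ hyperplanes in $\R^{a+1}$, whose coefficients are polynomials in time of degree at most $e$, has $O(N^{a+1-\delta})$ vertices in space-time. Consequently, with suitable constants $\delta>0$:
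\begin{itemize}
\item[(1)] $\mu(2,d,N)=O(N^{d-\delta})$ for every $d\ge3$.
\item[(2)] The Delaunay triangulation of $N$ points moving in $\R^a$ along polynomial trajectories of bounded degree undergoes $O(N^{a+1-\delta})$ flips.
\end{itemize}
\end{theorem*}

The classical bound in (2) is $N^{a+1+o(1)}$, see \cite{FL91,AGMR98}. In the plane, a near-quadratic bound is conjectured. Rubin \cite{Rub15} proved it for linear motion with unit speed, and more generally under topological hypotheses which require that any four points are cocircular at most three times. To our knowledge, no subcubic bound was known for polynomial trajectories, even for linear motion with arbitrary speeds. Our proof first bounds the number of \emph{distinct} triangles that ever appear, by extremal graph theory and planarity. It then passes from triangles to flips using random sampling \cite{CS89} and a variant of Sharir's induction on the index of a vertex \cite{Sha94}.

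Our savings $\delta$ are very small, and we do not determine the exponent of $\mu(\bd,N)$ when $n\ge3$ and $d_{n-1}\ge3$. We expect it to be $\kappa$ (Problem~\ref{prob: exponent}).

\section{Games, envelopes, and Nash}

\subsection{General notations}
We write $[m]\coloneqq\{1,\ldots,m\}$, and we put
\[
a\coloneqq d_{n-1}-1,\qquad b\coloneqq\sum_{i=1}^{n-2}(d_i-1),\qquad\text{so that}\qquad D=a+b,\qquad \kappa=b+\lceil a/2\rceil .
\]
For $i\in[n-1]$, we identify the probability simplex of player $i$ with a full-dimensional simplex in $\R^{d_i-1}$, by an affine map which we are free to choose. A mixed strategy profile of the first $n-1$ players is then a point $x=(x^{(1)},\ldots,x^{(n-1)})\in\R^D$. We also write $x=(w,y)$, where $y=x^{(n-1)}\in\R^a$ and $w\in\R^b$.

A function on $\R^D$ is \emph{multiaffine} if it is affine in each $x^{(i)}$. Giving the payoff tensor of player~$n$ is the same as giving $N$ multiaffine functions $u_1,\ldots,u_N$, where $u_k(x)$ is the expected payoff of the pure strategy $k$ against $x$. We identify the members of a family of functions with their indices. Implied constants never depend on $N$ or on the coefficients of the functions.

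\subsection{Preliminaries}

\begin{definition}
We denote by $\mu(\bd,N)$ the largest $M$ such that every game in some nonempty open set of games of format $(\bd,N)$ has at least $M$ Nash equilibria. We define $\sigma_s(\bd,N)$ in the same way, counting the $s$-subsets of $[N]$ that are contained in the support of player $n$ at some equilibrium.
\end{definition}

Both counts are semialgebraic functions of the payoffs, so these are their maxima over generic games. To prove an upper bound, it suffices to prove it on a dense set of games.

\begin{definition}
Let $(u_k)$ be a finite family of polynomial functions on $\R^D$. For $x\in\R^D$, let $K(x)$ be the set of those $k$ for which $u_k(x)$ is maximal. A set of indices is \emph{active} if it is contained in some $K(x)$. A point $x$ is a \emph{vertex} of the upper envelope if $|K(x)|=D+1$ and the gradients $\nabla u_k(x)$, $k\in K(x)$, are affinely independent.
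\end{definition}

There are finitely many vertices, and they persist under small perturbations of the functions. We use the following known results.

\begin{theorem}\label{thm: known}\leavevmode
\begin{itemize}
\item[(1)] \textup{(\cite{MM97}, \cite[Theorem 2.8]{APS25})} The number of totally mixed equilibria of a generic game of format $(k_1,\ldots,k_n)$ is bounded in terms of the format. It is zero if $k_n-1>\sum_{i<n}(k_i-1)$.
\item[(2)] \textup{(\cite{McM70})} For fixed $m$, an intersection of $L$ half-spaces in $\R^m$ has $O(L^{\lfloor m/2\rfloor})$ faces.
\item[(3)] \textup{(\cite{Sha94})} For fixed $D$ and every $\eps>0$, the upper envelope of $N$ polynomial functions of bounded degree on $\R^D$ has $O(N^{D+\eps})$ vertices.
\item[(4)] \textup{(\cite{KST54,Erd64})} For fixed $r,\ell\ge2$, an $r$-uniform hypergraph on $N$ vertices which contains no complete $r$-partite hypergraph with parts of size $\ell$ has $O(N^{r-1/\ell^{r-1}})$ edges. In particular, a graph without $K_{3,3}$ has $O(N^{5/3})$ edges.
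\end{itemize}
\end{theorem}

In (1) we allow $k_i=1$. Such players can be removed, and the statement is immediate if at most one player remains.

\subsection{Envelopes}\label{subsec: envelopes}
The next two propositions translate between equilibria and envelopes.

\begin{proposition}\label{prop: upper}
There is a constant $C=C(\bd)$ such that the following holds for a dense set of games of format $(\bd,N)$. No $D+2$ of the functions $u_k$ agree at a point, and the number of equilibria is at most
\[
C\,\bigl(\#\{\text{vertices}\}+\#\{\text{active sets of size at most }D\}\bigr).
\]
\end{proposition}
\begin{proof}
Apply Sard's theorem to the constant terms of the $u_k$. For almost all games, no $D+2$ of these functions agree at a point, and wherever $D+1$ of them agree their gradients are affinely independent. For almost all games, Theorem~\ref{thm: known}(1) also applies to every subgame. The support $K$ of player $n$ at an equilibrium then has size at most $D+1$, and each $K$ occurs for at most $C$ equilibria. Since $K$ consists of best responses, it is active. If $|K|=D+1$, then $K=K(x)$ for a vertex $x$.
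\end{proof}

The converse adapts the idea of unit vector games \cite{SvS16}.

\begin{proposition}\label{prop: lower}
Let $\kv$ be a set of vertices of the upper envelope of $N$ multiaffine functions. There exist a subset $\kv'\subseteq\kv$ with $|\kv'|\ge(D+1)^{-(D+1)}|\kv|$ and a nonempty open set of games of format $(\bd,N)$ with the following property. Each of these games has distinct equilibria indexed by $x\in\kv'$, in which the support of player $n$ is $K(x)$.
\end{proposition}
\begin{proof}
Choose the simplices of the first $n-1$ players so large that $\kv$ lies in the interior of their product, and let the given functions be the payoffs of player $n$. A uniformly random map $\chi\colon[N]\to\{0,\ldots,D\}$ is bijective on a given $K(x)$ with probability at least $(D+1)^{-(D+1)}$. Fix $\chi$ so that the set $\kv'$ of those $x\in\kv$ for which this happens has the required size.

Let $v_1,\ldots,v_D$ be the standard basis of $\R^D$, and let $v_0\coloneqq-(v_1+\cdots+v_D)$. When player $n$ plays $k$, give player $i<n$ the payoff $\langle v_{\chi(k)}^{(i)},x^{(i)}\rangle$. For $x\in\kv'$, let player $n$ use the uniform distribution $\pi$ on $K(x)$. Then $\sum_k\pi_kv_{\chi(k)}=0$, so the first $n-1$ players are indifferent among their strategies. The best responses of player $n$ are exactly the elements of $K(x)$. Hence $(x,\pi)$ is an equilibrium.

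The $D$ indifference equations of player $n$ involve only $x$, and they have a nonsingular Jacobian because $x$ is a vertex. The $D$ indifference equations of the other players form a nonsingular affine system in the distributions $\pi$ supported on $K(x)$. All remaining conditions are strict inequalities. By the implicit function theorem, these equilibria persist, with the same supports, in all nearby games.
\end{proof}

\section{Equilibria beyond the boundary format}

In Section~\ref{subsec: many} we construct games with many equilibria, and in Section~\ref{subsec: supports} we show that the exponent $\kappa$ of this construction is the threshold for supports. Section~\ref{subsec: moving}, which is independent of the first two, treats moving hyperplanes. Its applications are given in Section~\ref{subsec: applications}.

\subsection{Games with many equilibria}\label{subsec: many}
We combine a cyclic polytope with a grid of slabs. Related lower bounds for moving points and for Voronoi diagrams of flats appear in \cite{AGHV01,Aro02}.

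\begin{theorem}\label{thm: growth}
We have $\mu(\bd,N)=\Omega(N^\kappa)$ and $\sigma_\kappa(\bd,N)=\Omega(N^\kappa)$. For every $\eps>0$, we have $\mu(\bd,N)=O(N^{D+\eps})$. In particular, $\mu(2,\ldots,2,N)=N^{n-1+o(1)}$.
\end{theorem}
\begin{proof}
The upper bound follows from Proposition~\ref{prop: upper} and Theorem~\ref{thm: known}(3). The last assertion follows from the others, since $\kappa=D=n-1$ when all $d_i=2$.

For the lower bounds, write $w=(w_{i,r})$ with $i\in[n-2]$ and $r\in[d_i-1]\subseteq[a]$. For $r\in[a]$, set $\xi_r\coloneqq y_r+\sum_iw_{i,r}$, where the sum is over those $i$ for which $w_{i,r}$ is defined. Then $(w,\xi)$ is a linear coordinate system on $\R^D$. Let $M\coloneqq\lfloor(N-1)/(b+2)\rfloor$, let $\eta>0$ be small, and define
\begin{align*}
h_k&\coloneqq\sum_{r=1}^ak^r\xi_r-\eta\,k^{a+1},&&k\in[2M+1],\\
g_{i,r,c}&\coloneqq\tfrac1{16}-(w_{i,r}-c)(w_{i,r}-\xi_r-c),&&c\in[M].
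\end{align*}
The linear form $w_{i,r}-\xi_r$ does not involve the variables of player $i$, so all these functions are multiaffine. Add copies of the constant $-1$ to obtain $N$ functions.

Let $K$ be a union of $\lceil a/2\rceil$ of the pairs $\{2j,2j+1\}$, $j\in[M]$, together with the element $1$ if $a$ is even. Then $|K|=a+1$, and the polynomial
\[
P(t)\coloneqq\prod_{k\in K}(t-k)=t^{a+1}-\sum_{r=1}^a\xi_r^*t^r+v^*
\]
is positive on $[2M+1]\setminus K$. At $\xi=\eta\xi^*$ we have $h_k=\eta v^*-\eta P(k)$. Thus the maximum of the $h_k$ is $\eta v^*$, and it is attained exactly on $K$.

Now choose $c=c(i,r)\in[M]$ for each of the $b$ pairs $(i,r)$. For $\xi=\eta\xi^*$ and small $\eta$, the equation $g_{i,r,c}=\eta v^*$ has a simple root $w_{i,r}=c+\frac14+O(\eta)$. At this root, $g_{i,r,c'}\le-\frac12+O(\eta)$ for all $c'\ne c$. Here $N$ is fixed while $\eta\to0$. At the resulting point, the maximal functions are exactly the $h_k$ with $k\in K$ and the $b$ chosen functions $g_{i,r,c}$. The gradients of the former are affinely independent, by the Vandermonde determinant, and have no component along $w$. The gradient of $g_{i,r,c}$ has exactly one nonzero component along $w$, in position $(i,r)$. Hence this point is a vertex.

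We obtain $\binom{M}{\lceil a/2\rceil}M^b=\Omega(N^\kappa)$ vertices $x$. Each is determined by a $\kappa$-subset of $K(x)$, namely the even elements of $K$ and the chosen $g_{i,r,c}$. Proposition~\ref{prop: lower} gives both lower bounds.
\end{proof}

\begin{example}
For $\bd=(2,2)$, the construction uses the functions $k(y+w)-\eta k^2$ and $\frac1{16}+(w-c)(y+c)$. In this format the factor $N^\eps$ can be removed. Every multiaffine function is affine in $(w,y,wy)$, so each vertex lifts to a point on an edge of an intersection of $N$ half-spaces in $\R^4$. It is an isolated intersection of that edge with a quadric, so each edge carries at most two vertices. Theorem~\ref{thm: known}(2) and Proposition~\ref{prop: upper} give $\mu(2,2,N)=\Theta(N^2)$.\hfill$\diamondsuit$
\end{example}

\subsection{The supports of equilibria}\label{subsec: supports}
For fixed $w$, the functions $u_k$ are affine in $y$ and obey the Upper Bound Theorem. We show that each of the $b$ parameters raises the neighborliness by at most one. The appropriate language is that of model theory.

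Infinite sequences $S_1,\ldots,S_r$ of tuples in a real closed field are \emph{mutually indiscernible over} a tuple $w$ if the following holds. The truth of a first-order formula with parameters $w$, evaluated on finitely many terms of the sequences, depends only on the order of the indices within each sequence. If $w$ is empty, we omit it. Real closed fields are dp-minimal \cite{DGL11}, and the results of \cite{KOU13} on the dp-rank then give the following statement; see also \cite[Section 4.2]{Sim15}.

\begin{theorem}\label{thm: dp}
Let $S_1,\ldots,S_r$ be mutually indiscernible sequences in a real closed field, and let $w$ be a tuple of $b\le r$ elements of the field. Then some $r-b$ of these sequences are mutually indiscernible over $w$.
\end{theorem}

\begin{proposition}\label{prop: active}
There exists $\delta=\delta(\bd)>0$ such that any $N$ multiaffine functions, no $D+2$ of which agree at a point, have $O(N^{s-\delta})$ active sets of size $s$, for every fixed $s>\kappa$.
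\end{proposition}
\begin{proof}
Put $p\coloneqq\lceil a/2\rceil+1$, so that $\kappa+1=p+b$. A \emph{transversal} of some disjoint groups of functions consists of one function from each group. If $L$ is large enough, the following holds.
\begin{itemize}
\item[$(*)$] Given $p$ groups of $L$ affine functions on $\R^a$, no $D+2$ of which agree at a point, some transversal is not active.
\end{itemize}
Indeed, the region above all their graphs is a polyhedron in $\R^{a+1}$ with $O(L^{p-1})$ faces. Each face lies on at most $D+1$ graphs, so only $O(L^{p-1})$ of the $L^p$ transversals are active. Fix such an $L$. As $(*)$ is a first-order statement, it holds over every real closed field.

We claim that there is an $\ell$ such that, in any family as in the statement, the hypergraph of active $(\kappa+1)$-sets contains no complete $(\kappa+1)$-partite hypergraph with parts of size $\ell$. Theorem~\ref{thm: known}(4) then gives the case $s=\kappa+1$. The other cases follow, because subsets of active sets are active.

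Suppose that the claim fails for all $\ell$. Represent a multiaffine function by its tuple of coefficients, and note that an active set remains active in every subfamily containing it. By compactness and Ramsey's theorem, some real closed field contains mutually indiscernible sequences $(u^j_k)_{k\in\Z}$, $j\in[\kappa+1]$, of multiaffine functions such that
\begin{itemize}
\item[(i)] no $D+2$ of the functions agree at a point;
\item[(ii)] every transversal is active in every finite subfamily containing it.
\end{itemize}
By (ii), there is a point $(w,y)$ at which $u^1_0,\ldots,u^{\kappa+1}_0$ are maximal among the $u^j_k$ with $|k|\le L$. By Theorem~\ref{thm: dp}, we may assume that the first $p$ sequences are mutually indiscernible over $w$.

Consider the affine functions $u^j_k(w,\cdot)$ with $j\in[p]$ and $k\in[L]$, and any transversal $(k_1,\ldots,k_p)$. The assertion that this transversal is active is a formula with parameters $w$. Its truth does not change if we shift the indices of the $j$th sequence by $-k_j$ for every $j$. After this shift, the point $y$ shows that it is true. So all transversals are active, which contradicts $(*)$ and (i).
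\end{proof}

\begin{theorem}\label{thm: supports}
For every $\bd$ there exists $\delta>0$ such that $\sigma_s(\bd,N)=\Theta(N^s)$ if $s\le\kappa$, and $\sigma_s(\bd,N)=O(N^{s-\delta})$ if $s>\kappa$.
\end{theorem}
\begin{proof}
Let $s\le\kappa$. An $s$-set lies in at most $N^{\kappa-s}$ sets of size $\kappa$, so Theorem~\ref{thm: growth} gives $\sigma_s(\bd,N)=\Omega(N^s)$. The matching upper bound is trivial. For $s>\kappa$, a subset of the support of player $n$ at an equilibrium is active, and we conclude by Propositions~\ref{prop: upper} and~\ref{prop: active}.
\end{proof}

\subsection{Envelopes of moving hyperplanes}\label{subsec: moving}
In this subsection we fix $a\ge2$ and $e\ge1$, and constants depend only on $a$, $e$, and, where it appears, $\eps$. A \emph{moving hyperplane} is a function
\[
u(y,t)=\langle\alpha(t),y\rangle+\gamma(t),\qquad(y,t)\in\R^a\times\R,
\]
where $\gamma$ and the entries of $\alpha$ are polynomials of degree at most $e$. At each time $t$, its graph is a hyperplane in the space $\R^{a+1}$ with coordinates $(y,v)$. The words ``above'' and ``below'' refer to $v$, and they are meant strictly.

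\begin{theorem}\label{thm: moving}
There exists $\delta=\delta(a,e)>0$ such that the upper envelope of $N$ moving hyperplanes, viewed as functions of $(y,t)$, has $O(N^{a+1-\delta})$ vertices.
\end{theorem}

For a set $I$ of $a+1$ indices, let $A_I(t)$ be the determinant with rows $(1,\alpha_k(t))$, $k\in I$. For a set $Q$ of $a+2$ indices, let $B_Q(t)$ be the determinant with rows $(1,\alpha_k(t),\gamma_k(t))$, $k\in Q$. These polynomials have degree at most $(a+1)e$, and their real roots are the \emph{critical times} of the family. The family is \emph{in general position} if all these roots are simple and no two of the polynomials share a real root.

Such families are dense. Indeed, at a fixed time, the values and first derivatives of the $\alpha_k$ and $\gamma_k$ are independent linear forms in their coefficients. As polynomials in the values, the determinants are irreducible and pairwise nonproportional. So a double or common root at this time is a condition of codimension at least two, and the union over all times has codimension at least one.

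Assume general position. If $A_I(t)\ne0$, the hyperplanes of $I$ meet in a single point $z_I(t)$. Expanding $B_Q$ along its last column gives polynomials $\lambda_k=\pm A_{Q\setminus\{k\}}$ such that
\begin{equation}\label{eq: relation}
\sum_{k\in Q}\lambda_k(t)=0,\qquad\sum_{k\in Q}\lambda_k(t)\,\bigl(u_k(y,t)-v\bigr)=B_Q(t)\quad\text{for all }(y,v).
\end{equation}
Hence the signed height of the hyperplane $k$ over the point $z_{Q\setminus\{k\}}(t)$ is
\begin{equation}\label{eq: height}
B_Q(t)/\lambda_k(t).
\end{equation}
At a noncritical time $t$, we call $I$ a \emph{corner} of the family if all other hyperplanes pass below $z_I(t)$. If there are at least $a+1$ hyperplanes, the points on or above all of them form a simple pointed polyhedron, whose extreme points correspond to the corners. By \eqref{eq: height}, the set of corners is constant on every interval without critical times.

An \emph{event} is a pair $(Q,t)$ with $B_Q(t)=0$. At an event, the hyperplanes of $Q$ meet in a single point $(y,v)$, and no other hyperplane contains this point. The \emph{depth} of the event in a subfamily containing $Q$ is the number of hyperplanes of that subfamily passing above the point.

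Every vertex gives an event of depth zero, and the converse also holds. To see this, differentiate \eqref{eq: relation} with respect to $t$. At an event we obtain $\sum_k\lambda_k\,\partial_tu_k=B_Q'(t)\ne0$. Up to scaling, $(\lambda_k)$ is the only affine dependence among the $\alpha_k(t)$, so the full gradients are affinely independent.

\begin{lemma}\label{lem: escape}
For every event $(Q,t_0)$ there is a $k\in Q$ such that the hyperplane $k$ passes below $z_{Q\setminus\{k\}}(t)$ just before $t_0$, and above it just after $t_0$.
\end{lemma}
\begin{proof}
The numbers $\lambda_k(t_0)$ are nonzero and sum to zero. Choose one with the sign of $B_Q'(t_0)$, and use \eqref{eq: height}.
\end{proof}

The saving in Theorem~\ref{thm: moving} comes from the next lemma. It is a one-parameter counterpart of Proposition~\ref{prop: active}, with an elementary proof. Set
\[
m\coloneqq1+(a+1)\,e\binom{a+5}{3},\qquad\theta\coloneqq\frac1{15m}.
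\]
A family of $a+4$ moving hyperplanes in general position has fewer than $m$ critical times.

\begin{lemma}\label{lem: corners}
In a family of $N$ moving hyperplanes in general position, the number of sets that are corners at some time is $O(N^{a+1-\theta})$.
\end{lemma}
\begin{proof}
Fix a set $J$ of $a-2$ indices. Let $\kh$ be the set of triples $H$, disjoint from $J$, such that $H\cup J$ is a corner at some time $t(H)$. We may choose these times pairwise distinct. Write $|\kh|=\rho N^3$. It suffices to prove that $\rho=O(N^{-\theta})$, so we may assume that $\rho\ge N^{-\theta}$ and that $N$ is large.

Let $L\coloneqq\lceil16m^3/\rho^2\rceil$, so that $m\le L\le|\kh|$. Divide $\R$ into disjoint intervals $T_1,\ldots,T_L$, each containing at most $2|\kh|/L$ of the times $t(H)$. For a pair $P$ of indices, let $\deg_j(P)$ be the number of $H\in\kh$ with $P\subset H$ and $t(H)\in T_j$. For each $P$, \emph{mark} $m$ values of $j$ with the largest $\deg_j(P)$, and let $f(P)$ be the smallest of these $m$ degrees.

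Let $G_j$ be the graph formed by the pairs for which $j$ is marked. Then $\sum_j|G_j|\le mN^2/2$, and $G_j$ has at most $|G_j|^{3/2}$ triangles. Therefore the number of $H\in\kh$ whose interval is marked for all three pairs in $H$ is at most
\[
\sum_{j=1}^L\min\Bigl\{\frac{2|\kh|}L,\,|G_j|^{3/2}\Bigr\}\le\Bigl(\frac{2|\kh|}L\Bigr)^{1/3}\sum_{j=1}^L|G_j|\le\frac{\rho N^3}4.
\]
Every other triple contributes to an unmarked degree of some pair $P$, and such a degree is at most $f(P)$. Thus $\sum_Pf(P)\ge\rho N^3/(2L)$. There are at most $N^2$ pairs, so convexity gives
\[
\sum_Pf(P)^m\ge N^2\Bigl(\frac{\rho N}{2L}\Bigr)^m.
\]

Consider sequences $((k_1,j_1),\ldots,(k_m,j_m))$ with $k_i\in[N]$ and $1\le j_1<\cdots<j_m\le L$. Such a sequence \emph{fits} $P$ if, for all $i$, the set $P\cup\{k_i\}$ belongs to $\kh$ and its time lies in $T_{j_i}$. At least $f(P)^m$ sequences fit $P$, and there are at most $(NL)^m$ sequences. So some sequence fits all the edges of a graph $G$ with
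\begin{equation}\label{eq: graph}
|G|\ge N^2\Bigl(\frac{\rho}{2L^2}\Bigr)^m=\Omega(\rho^{5m}N^2).
\end{equation}

Suppose that $G$ contains $K_{3,3}$. Let $\ks$ be the subfamily formed by $J$ and the six vertices of this subgraph. One of the $m$ disjoint intervals $T_{j_i}$ contains no critical time of $\ks$; call it $T$. For each of the nine edges $P$, there is a time in $T$ at which the hyperplanes of $J\cup P$ have a common point with no hyperplane above it. At that time, $J\cup P$ is contained in a corner of $\ks$. But the corners of $\ks$ are constant on $T$. Hence all nine sets $J\cup P$ are contained in corners of $\ks$ \emph{at the same time}.

At such a time, consider the simple polyhedron defined by $\ks$ and its face cut out by $J$, which is the whole polyhedron if $a=2$. This face is a three-dimensional convex polyhedron, and the adjacency graph of its facets contains $K_{3,3}$. This is impossible, since that graph is planar. So $|G|=O(N^{5/3})$ by Theorem~\ref{thm: known}(4), and \eqref{eq: graph} yields $\rho=O(N^{-1/(15m)})$.
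\end{proof}

Lemma~\ref{lem: corners} does not yet bound the vertices, because one corner may disappear and return many times. We will therefore apply it inside small regions.

We first fix the setting. Let $\kf$ be the family in Theorem~\ref{thm: moving}. Choose a bounded open box $W=Y\times(t_-,t_+)\subset\R^a\times\R$ containing all its vertices. Add $a+1$ \emph{auxiliary} hyperplanes, constant in time, with two properties:
\begin{itemize}
\item[(i)] for $t\in[t_-,t_+]$, every $\alpha_k(t)$ with $k\in\kf$ lies in the interior of the simplex spanned by the auxiliary gradients;
\item[(ii)] on the closure of $W$, every auxiliary function is smaller than every function of $\kf$.
\end{itemize}
Both properties and all vertices of $\kf$ survive small perturbations. So we may assume that $\kf$ together with the auxiliary hyperplanes is in general position. An event is \emph{in $W$} if $(y,t)\in W$, where $(y,v)$ is its point.

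A \emph{prism} $\Pi$ is given by an open interval $T$ and by sets $I_1,\ldots,I_{a+1}$ of $a+1$ indices each, such that no $A_{I_i}$ vanishes on $T$. For $t\in T$, we let $\Pi(t)$ be the set of points lying on or vertically above the convex hull of $z_{I_1}(t),\ldots,z_{I_{a+1}}(t)$. An event \emph{lies in} $\Pi$ if its time $t$ is in $T$ and its point is in $\Pi(t)$.

The next lemma follows the sampling method of \cite{CS89}. Random priorities were used to triangulate moving configurations in \cite{KRS11}.

\begin{lemma}\label{lem: prisms}
Let $\kg\subseteq\kf$ have $N\ge2$ members, and let $1\le q\le N$ and $\eps>0$. There are $O(N^\eps(N/q)^{a+1})$ prisms $\Pi$, each with a subfamily $\kg_\Pi\subseteq\kg$ of size $O(q)$, such that:
\begin{itemize}
\item[(1)] every hyperplane of $\kg$ that passes through or above a point of some $\Pi(t)$ belongs to $\kg_\Pi$;
\item[(2)] all but $O(N^\eps(N/q)^{a+1})$ of the events in $W$ of depth zero in $\kg$ lie in one of the prisms.
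\end{itemize}
\end{lemma}
\begin{proof}
\emph{The sample.} Let $I$ be a set of $a+1$ hyperplanes, each in $\kg$ or auxiliary, and let $T$ be an open interval on which $A_I$ does not vanish. Denote by $X(I,T)$ the set of members of $\kg$ that pass above $z_I(t)$ for some $t\in T$. For fixed $I$, the roots of $A_I$ and of the $B_{I\cup\{k\}}$ cut the line into $O(N)$ open pieces. The set $X(I,T)$ depends only on the first and last piece that $T$ meets. So there are $O(N^{a+3})$ distinct sets $X(I,T)$.

Sample the members of $\kg$ independently with probability $\min\{1,C\log N/q\}$, where $C$ is a large constant. A union bound and Markov's inequality show that there is a set $\kr\subseteq\kg$ of size $r=O((N/q)\log N)$ meeting every $X(I,T)$ of size greater than $q$. We may take $\kr$ nonempty. Let $\kr^+$ be $\kr$ together with the auxiliary hyperplanes. For the rest of this proof, corners and critical times refer to $\kr^+$, times lie in $(t_-,t_+)$, and we consider only corners that contain a member of $\kr$.

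\emph{Changes of corners.} By (i), the facets supported by members of $\kr$ are uniformly bounded. Near a root of $A_I$, the point $z_I(t)$ tends to infinity by \eqref{eq: height}, so $I$ is not a corner there. Hence the set of corners changes only at events $(Q,\tau)$ of depth zero in $\kr^+$, and only subsets of $Q$ appear or disappear. By Theorem~\ref{thm: known}(3), there are $O(r^{a+1+\eps/2})$ such events.

\emph{The prisms.} Choose a uniformly random order of the $(a+1)$-subsets of $\kr^+$. Let $t$ be noncritical, and let $J\subseteq\kr^+$ contain a member of $\kr$. Write $C_J(t)$ for the set of corners containing $J$. If this set is nonempty, its first element is the \emph{leader} of $J$ at time $t$. A \emph{flag} at time $t$ is a chain $J_1\subset\cdots\subset J_{a+1}$ with $|J_i|=i$, where $J_1\subseteq\kr$ and $J_{a+1}$ is a corner. Its \emph{simplex} is the convex hull of the points $z_I(t)$, where $I$ runs over the leaders of $J_1,\ldots,J_{a+1}$.

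A polytope is covered by the convex hulls of one of its extreme points with each of its facets. By induction on the dimension, the simplices of the flags cover all facets supported by members of $\kr$.

For each chain, take the maximal open intervals $T$ such that, at all noncritical times of $T$, the chain is a flag and has the same leaders $I_1,\ldots,I_{a+1}$. No $A_{I_i}$ vanishes on $T$, so these data define a prism $\Pi$.

At most $O(r^{a+1})$ of the prisms begin at $t_-$. Any other prism begins at an event $(Q,\tau)$ of depth zero in $\kr^+$. The corners that appear at $\tau$ account for $O(1)$ prisms. For the remaining ones, the flag exists on both sides of $\tau$, and the leader of one of its sets $J$ changes. Then either the old leader is a corner that disappears, or the new leader is a corner that appears. There are $O(1)$ choices for this corner $I\subset Q$ and for $J\subseteq I$.

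Let $t$ be a time close to $\tau$ at which $I$ is a corner. The probability that $I$ is the leader of $J$ is $1/|C_J(t)|$, and at most $(a+1)!\,|C_J(t)|$ flags contain $J$. So the expected number of prisms beginning at $\tau$ is $O(1)$. We fix an order for which the total number of prisms is $O(r^{a+1+\eps/2})$, which is $O(N^\eps(N/q)^{a+1})$.

\emph{Proof of \textup{(1)}.} Let $\kg_\Pi$ consist of the members of $\kg$ in $\bigcup_i\bigl(I_i\cup X(I_i,T)\bigr)$. No member of $\kr$ passes above $z_{I_i}(t)$ at a noncritical time of $T$, and by continuity none does at any time of $T$. Thus $|X(I_i,T)|\le q$, and $|\kg_\Pi|=O(q)$. A hyperplane passing through or above a point of $\Pi(t)$ passes through or above some $z_{I_i}(t)$. If it passes through this point and is not in $I_i$, then it passes above $z_{I_i}$ at some nearby times, because the roots in \eqref{eq: height} are simple. In all cases it belongs to $\kg_\Pi$.

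\emph{Proof of \textup{(2)}.} Let $(Q,t)$ be an event in $W$ of depth zero in $\kg$. If $t$ is critical for $\kr^+$, then $Q\subseteq\kr$ by general position. By (ii), the event then has depth zero in $\kr^+$, and there are only $O(r^{a+1+\eps/2})$ such events. If $t$ is noncritical, the point of the event lies on or above the envelope of $\kr^+$. By (ii), it lies over a facet supported by a member of $\kr$. Hence the event lies in a prism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: moving}]
For $\kg\subseteq\kf$ and $j\ge1$, let $\nu_j(\kg)$ be the number of $(a+2)$-sets $Q\subseteq\kg$ that have at least $j$ events in $W$ of depth zero in $\kg$. Each $Q$ has at most $E\coloneqq(a+1)e$ events. Thus $\nu_{E+1}=0$, and $\kf$ has at most $E\,\nu_1(\kf)$ vertices in $W$. We prove by descending induction on $j$ that
\begin{equation}\label{eq: induction}
\nu_j(\kg)=O\bigl(|\kg|^{a+1-\delta_j}\bigr),\qquad\delta_j\coloneqq(\theta/5)^{E+1-j}.
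\end{equation}
The theorem follows with $\delta=\delta_1$.

Assume \eqref{eq: induction} for $j+1$ and all subfamilies, and write $N=|\kg|$. Apply Lemma~\ref{lem: prisms} with $q=N^{\delta_{j+1}/4}$ and $\eps=\theta\delta_{j+1}/20$. Let $q'\ge2$ be an upper bound for all $|\kg_\Pi|$, with $q'=\Theta(q)$. We divide the sets $Q$ counted by $\nu_j(\kg)$ into two classes.

\emph{First class: $Q$ has at least $j+1$ events in $W$ of depth at most $q'$ in $\kg$.} Let $\ks$ contain each member of $\kg$ independently with probability $1/q'$. Fix $j+1$ such events of $Q$. With probability at least $(q')^{-(a+2)}4^{-(j+1)}$, the set $\ks$ contains $Q$ and none of the at most $(j+1)q'$ hyperplanes passing above these events. In that case $Q$ is counted by $\nu_{j+1}(\ks)$. By the induction hypothesis and Jensen's inequality, the expectation of $\nu_{j+1}(\ks)$ is $O((N/q)^{a+1-\delta_{j+1}})$. So the first class has size
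\[
O\bigl(q^{a+2}(N/q)^{a+1-\delta_{j+1}}\bigr)=O\bigl(N^{a+1-\delta_{j+1}}q^2\bigr)=O\bigl(N^{a+1-\delta_{j+1}/2}\bigr).
\]

\emph{Second class: all other sets $Q$.} Such a set has exactly $j$ events in $W$ of depth at most $q'$, and all of them have depth zero. Let $(Q,t)$ be the last one. Discarding $O(N^\eps(N/q)^{a+1})$ sets, we may assume that it lies in a prism $\Pi$ with time interval $T$. Choose $k\in Q$ as in Lemma~\ref{lem: escape}, and let $I\coloneqq Q\setminus\{k\}$. By Lemma~\ref{lem: prisms}(1), we have $I\subseteq\kg_\Pi$. Just before $t$, the set $I$ is a corner of $\kg$, and hence of $\kg_\Pi$. By Lemma~\ref{lem: corners}, there are only $O(q^{a+1-\theta})$ possible sets $I$ for each $\Pi$.

Let $S(\Pi,I)$ be the set of times $\tau\in T$ such that $A_I(\tau)\ne0$, the point $z_I(\tau)$ lies in $\Pi(\tau)$, and its $y$-coordinate lies in $Y$. This subset of $\R$ is defined by a first-order formula of bounded size with real parameters, so it has $O(1)$ connected components. We assign to $Q$ the prism $\Pi$, the set $I$, and the component of $S(\Pi,I)$ containing $t$.

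This assignment is injective. Indeed, suppose that $Q'\ne Q$ receives the same data, with event time $t'$. General position gives $t'\ne t$, and by symmetry we may assume that $t'>t$. The point $z_I$ moves continuously on $[t,t']$. The hyperplane $k$ passes above it just after $t$. It does not do so at time $t'$, because $(Q',t')$ has depth zero. Hence there is an event $(Q,t'')$ with $t<t''\le t'$. This event is in $W$ and lies in $\Pi$, so its depth is at most $q'$ by Lemma~\ref{lem: prisms}(1). This contradicts the choice of $t$.

The second class therefore has size
\[
O\bigl(N^\eps(N/q)^{a+1}q^{a+1-\theta}\bigr)=O\bigl(N^{a+1+\eps}q^{-\theta}\bigr)=O\bigl(N^{a+1-\theta\delta_{j+1}/5}\bigr).
\]
Adding the two bounds proves \eqref{eq: induction} for $j$.
\end{proof}

\subsection{Three-player games and Delaunay triangulations}\label{subsec: applications}

\begin{corollary}\label{cor: 2dN}
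For every $d\ge3$ there exists $\delta>0$ such that
\[
\mu(2,d,N)=\Omega\bigl(N^{\lfloor d/2\rfloor+1}\bigr)\qquad\text{and}\qquad\mu(2,d,N)=O\bigl(N^{d-\delta}\bigr).
\]
\end{corollary}
\begin{proof}
Here $a=d-1$, $b=1$, $D=d$, and $\kappa=\lfloor d/2\rfloor+1<D$. The lower bound is Theorem~\ref{thm: growth}. With $t=w$, the functions $u_k$ are moving hyperplanes with $e=1$. By Theorem~\ref{thm: moving}, their envelope has $O(N^{d-\delta})$ vertices. By Proposition~\ref{prop: active}, after decreasing $\delta$, they have $O(N^{d-\delta})$ active sets of size at most $d$. Now apply Proposition~\ref{prop: upper}.
\end{proof}

Let $p_1(t),\ldots,p_N(t)$ be moving points in $\R^a$. A \emph{flip} of their Delaunay triangulation is a time together with $a+2$ of the points such that, at this time, these points affinely span $\R^a$ and lie on a sphere, all other points are strictly outside that sphere, and the cosphericity determinant of the $a+2$ points has a simple zero. For trajectories in general position, these are the changes of the triangulation at empty spheres of finite radius. Each of the remaining changes, on the convex hull, involves $a+1$ points on a hyperplane. Such a change is a flip of the hull in $\R^a$, and there are $O(N^{a+\eps})$ of them by Theorem~\ref{thm: known}(3).

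\begin{corollary}\label{cor: Delaunay}
For all $a\ge2$ and $e\ge1$ there exists $\delta>0$ such that the Delaunay triangulation of $N$ points in $\R^a$, whose coordinates are polynomials in time of degree at most $e$, undergoes $O(N^{a+1-\delta})$ flips. In particular, the number of flips in the plane is $O(N^{3-\delta})$.
\end{corollary}
\begin{proof}
Put $u_k(y,t)\coloneqq2\langle p_k(t),y\rangle-\|p_k(t)\|^2=\|y\|^2-\|y-p_k(t)\|^2$. These are moving hyperplanes of degree at most $2e$, and $B_Q$ is a nonzero multiple of the cosphericity determinant of $Q$. At the center $y$ of the sphere of a flip, the maximal functions are exactly those of its $a+2$ points. The vectors $\alpha_k(t)=2p_k(t)$ of these points have a unique affine dependence up to scaling. As before, differentiating \eqref{eq: relation} shows that $(y,t)$ is a vertex. Distinct flips give distinct vertices, so Theorem~\ref{thm: moving} applies.
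\end{proof}

\begin{remark}
For any format with $d_{n-1}\ge3$, Proposition~\ref{prop: active} bounds the number of active $D$-sets by $O(N^{D-\delta})$. Our passage from this bound to $\mu(\bd,N)=O(N^{D-\delta})$ uses Lemma~\ref{lem: prisms}, which we have proved only for a single parameter. This is why Corollary~\ref{cor: 2dN} is restricted to $b=1$.
\end{remark}

Theorems~\ref{thm: growth} and~\ref{thm: supports} suggest the following question.

\begin{problem}\label{prob: exponent}
Is $\mu(\bd,N)=N^{\kappa+o(1)}$ for every $\bd$?
\end{problem}

The answer is positive for two players, and when the first $n-1$ players are binary. The next case, $\bd=(2,3)$, already contains the near-quadratic bound of \cite{Rub15} for linear motion with unit speed. Indeed, for such a motion the functions in the proof of Corollary~\ref{cor: Delaunay} become multiaffine after adding $t^2$ to each of them, and Proposition~\ref{prop: lower} turns a constant fraction of the flips into Nash equilibria.

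\begin{thebibliography}{AGMR98}

\bibitem[AGHV01]{AGHV01}
P.~K. Agarwal, L.~J. Guibas, J.~Hershberger, and E.~Veach.
\newblock Maintaining the extent of a moving point set.
\newblock {\em Discrete Comput. Geom.}, 26(3):353--374, 2001.

\bibitem[AGMR98]{AGMR98}
G.~Albers, L.~J. Guibas, J.~S.~B. Mitchell, and T.~Roos.
\newblock Voronoi diagrams of moving points.
\newblock {\em Internat. J. Comput. Geom. Appl.}, 8(3):365--379, 1998.

\bibitem[APS25]{APS25}
H.~Abo, I.~Portakal, and L.~Sodomaco.
\newblock A vector bundle approach to {N}ash equilibria.
\newblock arXiv:2504.03456, 2025.

\bibitem[Aro02]{Aro02}
B.~Aronov.
\newblock A lower bound on {V}oronoi diagram complexity.
\newblock {\em Inform. Process. Lett.}, 83(4):183--185, 2002.

\bibitem[CS89]{CS89}
K.~L. Clarkson and P.~W. Shor.
\newblock Applications of random sampling in computational geometry, {II}.
\newblock {\em Discrete Comput. Geom.}, 4(5):387--421, 1989.

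\bibitem[DGL11]{DGL11}
A.~Dolich, J.~Goodrick, and D.~Lippel.
\newblock Dp-minimality: basic facts and examples.
\newblock {\em Notre Dame J. Form. Log.}, 52(3):267--288, 2011.

\bibitem[Erd64]{Erd64}
P.~Erd\H{o}s.
\newblock On extremal problems of graphs and generalized graphs.
\newblock {\em Israel J. Math.}, 2:183--190, 1964.

\bibitem[FL91]{FL91}
J.-J. Fu and R.~C.~T. Lee.
\newblock Voronoi diagrams of moving points in the plane.
\newblock {\em Internat. J. Comput. Geom. Appl.}, 1(1):23--32, 1991.

\bibitem[HV24]{HV24}
C.~Hertling and M.~Vuji\'c.
\newblock Maximal number of mixed {N}ash equilibria in generic games where each player has two pure strategies.
\newblock arXiv:2412.17890, 2024.

\bibitem[ITS26]{ITS26}
C.~Ickstadt, T.~Theobald, and B.~von Stengel.
\newblock Equilibrium numbers in non-square bimatrix games.
\newblock arXiv:2609.24878, 2026.

\bibitem[Kei97]{Kei97}
H.~Keiding.
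\newblock On the maximal number of {N}ash equilibria in an $n\times n$ bimatrix game.
\newblock {\em Games Econom. Behav.}, 21:148--160, 1997.

\bibitem[KKV26]{KKV26}
L.~Kayser, J.~Kocutar, and M.~Verdonck.
\newblock Nash discriminants and the maximum number of {N}ash equilibria of binary games.
\newblock arXiv:2612.50105, 2026.

\bibitem[KOU13]{KOU13}
I.~Kaplan, A.~Onshuus, and A.~Usvyatsov.
\newblock Additivity of the dp-rank.
\newblock {\em Trans. Amer. Math. Soc.}, 365(11):5783--5804, 2013.

\bibitem[KRS11]{KRS11}
H.~Kaplan, N.~Rubin, and M.~Sharir.
\newblock A kinetic triangulation scheme for moving points in the plane.
\newblock {\em Comput. Geom.}, 44(4):191--205, 2011.

\bibitem[KST54]{KST54}
T.~K\H{o}v\'ari, V.~T. S\'os, and P.~Tur\'an.
\newblock On a problem of {K}. {Z}arankiewicz.
\newblock {\em Colloq. Math.}, 3:50--57, 1954.

\bibitem[McM70]{McM70}
P.~McMullen.
\newblock The maximum numbers of faces of a convex polytope.
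\newblock {\em Mathematika}, 17:179--184, 1970.

\bibitem[MM97]{MM97}
R.~D. McKelvey and A.~McLennan.
\newblock The maximal number of regular totally mixed {N}ash equilibria.
\newblock {\em J. Econom. Theory}, 72(2):411--425, 1997.

\bibitem[NPST26]{NPST26}
E.~Neuhaus, I.~Portakal, L.~Sodomaco, and K.~Tung.
\newblock Nashtopes and their {A}-discriminants.
\newblock arXiv:2610.29889, 2026.

\bibitem[Rub15]{Rub15}
N.~Rubin.
\newblock On kinetic {D}elaunay triangulations: a near-quadratic bound for unit speed motions.
\newblock {\em J. ACM}, 62(3):Art. 25, 2015.

\bibitem[Sha94]{Sha94}
M.~Sharir.
\newblock Almost tight upper bounds for lower envelopes in higher dimensions.
\newblock {\em Discrete Comput. Geom.}, 12(3):327--345, 1994.

\bibitem[Sim15]{Sim15}
P.~Simon.
\newblock {\em A guide to {NIP} theories}, volume~44 of {\em Lecture Notes in Logic}.
\newblock Cambridge University Press, 2015.

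\bibitem[SvS16]{SvS16}
R.~Savani and B.~von Stengel.
\newblock Unit vector games.
\newblock {\em Int. J. Econ. Theory}, 12(1):7--27, 2016.

\bibitem[Vid17]{Vid17}
R.~Vidunas.
\newblock Counting derangements and {N}ash equilibria.
\newblock {\em Ann. Comb.}, 21(1):131--152, 2017.

\bibitem[vS99]{vS99}
B.~von Stengel.
\newblock New maximal numbers of equilibria in bimatrix games.
\newblock {\em Discrete Comput. Geom.}, 21(4):557--568, 1999.

\bibitem[Wil71]{Wil71}
R.~Wilson.
\newblock Computing equilibria of $n$-person games.
\newblock {\em SIAM J. Appl. Math.}, 21(1):80--87, 1971.

\end{thebibliography}

\end{document}
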